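\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}

\newenvironment{txteq}
 {\begin{equation}\begin{minipage}[c]{0.85\textwidth}\em}
 {\end{minipage}\end{equation}\ignorespacesafterend}

\newcommand{\R}{\mathbb R}
\newcommand{\sm}{\smallsetminus}
\newcommand{\sub}{\subseteq}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\cost}{cost}

\title{Connectivity and removable paths\\ in finite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We prove the path removal conjecture of Lov\'asz from 1975: for every~$k$ there is an integer $f(k)$ such that any two vertices of an $f(k)$-connected graph are joined by an induced path whose deletion leaves a $k$-connected graph. The path can be chosen to avoid any $k$ other given vertices.

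It follows that every graph of large enough connectivity contains a subdivision of any given graph, with prescribed branch vertices, whose deletion leaves a $k$-connected graph. A~partition conjecture of Thomassen, proposed as a route to such results, turns out to be false.

Our path is a shortest path for vertex weights supplied by Brouwer's fixed point theorem. The main work lies in a theorem about the separations of a graph whose vertices are laid out as intervals of the real line.
\end{abstract}

\section{Introduction}

How much of the connectivity of a graph can be kept when a path between two given vertices is deleted? By a theorem of Tutte~\cite{Tutte}, any two vertices of a 3-connected graph are joined by a path whose deletion leaves a connected graph. In 1975, Lov\'asz~\cite{Lovasz} conjectured that this is the first case of a general law: that for every~$k$ there is an integer $f(k)$ such that any two vertices of an $f(k)$-connected graph~$G$ are joined by a path~$P$ for which $G-V(P)$ is $k$-connected. Chen, Gould and Yu~\cite{CGY}, and independently Kriesell~\cite{Kriesell}, proved this for $k=2$, with $f(2)=5$. As far as we know, the existence of $f(k)$ has remained open for every $k\ge3$.

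The difficulty is tied to the old problem of decomposing a graph into its highly connected pieces. For $k\le 2$ one can choose~$P$ so as to make a component or a block of $G-V(P)$ as large as possible. The other pieces of $G-V(P)$ contribute nothing to its connectivity, so they are free to be used for rerouting~$P$. For larger~$k$, the natural pieces are the $k$-blocks. Extending work of Dunwoody and Kr\"on~\cite{DK}, Carmesin, Diestel, Hundertmark and Stein~\cite{CDHS} showed that these can always be arranged in a canonical tree; see \cite{BCKP,KP} for recent decompositions of related kinds. But a $k$-block may owe its connectivity to paths through other parts of that tree, and rerouting~$P$ through those parts can destroy it. Moreover, the separations of~$G$ that stand in our way are those whose separators lie almost entirely on~$P$. They have unbounded order, they change with~$P$, and they cross.

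Several relaxations of the conjecture are known. Thomassen~\cite{Thomassen} proved that every $(k+3)$-connected graph has a cycle whose deletion leaves a $k$-connected graph. K\"uhn and Osthus~\cite{KO} showed that, if the connectivity is large enough, the cycle can be replaced with a subdivision of any given graph. In neither result can one prescribe vertices of the subgraph to be deleted. Kawarabayashi, Lee, Reed and Wollan~\cite{KLRW} did obtain an induced path with prescribed ends, but they delete only its edges.

In this paper we prove the conjecture, in the following stronger form.

\begin{thm1}
For every integer $k\ge1$ there is an integer $f(k)$ with the following property. If $G$ is an $f(k)$-connected graph, $s,t$ are two of its vertices, and $X$ is a set of at most $k$ other vertices, then $G-X$ contains an induced $s$--$t$ path~$P$ such that $G-V(P)$ is $k$-connected.
\end{thm1}

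\noindent
The proof gives $f(k)=2^{O(k^5\log k)}$ for $k\to\infty$. Applying Theorem~1 to $G-st$, we see that every edge $st$ of an $(f(k)+1)$-connected graph~$G$ lies on an induced cycle whose deletion leaves a $k$-connected graph. The set~$X$ allows us to remove several paths in turn, and thereby to prescribe the branch vertices in the theorem of K\"uhn and Osthus:

\begin{thm2}
For every graph~$H$ and every $k\ge1$ there is an integer~$g$ such that every $g$-connected graph~$G$ contains, for every injection $V(H)\to V(G)$, a subdivision $H'$ of~$H$ with these branch vertices such that $G-V(H')$ is $k$-connected.
\end{thm2}

Our approach is to give the vertices of~$G$ weights, and to take as~$P$ an $s$--$t$ path of least weight. If $G-V(P)$ is not $k$-connected, then some minimal separator of~$G$ lies almost entirely on~$P$, and it is natural to raise the weight of its lightest vertex. If no path were as desired, Brouwer's theorem would give us weights that are in equilibrium for this process: every vertex of positive weight would be the lightest vertex of such a separator, for some path of least weight.

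We then show that a highly connected graph admits no such equilibrium. We shall not try to make the separations involved nested. Instead we split~$G$ along them, one at a time and in order of decreasing weight, always keeping a side whose boundary is small in a suitable average sense. The idea of keeping the better side goes back to Mader's proof that dense graphs have highly connected subgraphs~\cite{Mader}; a version of it that controls the boundary appears in~\cite{KO}. Our separators can be arbitrarily large, however, and their weights can range over arbitrarily many orders of magnitude. Most of our effort goes into ensuring that the small losses incurred at each order of magnitude do not add up.

Section~\ref{sec:layouts} introduces layouts of graphs and states our central result about them, Theorem~\ref{thm:layout}. In Section~\ref{sec:paths} we deduce Theorems 1 and~2 from it. Section~\ref{sec:regions} explains how we measure the boundary of a vertex set, and how this behaves when the set is split. Section~\ref{sec:scales} completes the proof of Theorem~\ref{thm:layout}. In Section~\ref{sec:outlook} we disprove Thomassen's conjecture and mention two open problems. Apart from Brouwer's theorem, the paper is self-contained.

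\section{Separations and layouts}\label{sec:layouts}

Let $G=(V,E)$ be a finite graph, and fix an integer $k\ge1$. Our basic terminology is that of~\cite{Diestel}. A~\emph{separation} of~$G$ is a pair $(A,B)$ of sets with $A\cup B=V$ such that no edge joins $A\sm B$ to $B\sm A$. Its \emph{separator} is $A\cap B$. Following~\cite{CDHS}, we call $(A,B)$ \emph{tight} if each vertex of its separator has neighbours both in $A\sm B$ and in~$B\sm A$. In an $f$-connected graph, a non-empty separator of a tight separation has at least $f$ vertices.

A \emph{layout} of~$G$ assigns to every vertex~$v$ a closed interval $I_v\sub\R$, so that the intervals of adjacent vertices meet. We allow $I_v$ to be a single point or all of~$\R$; otherwise it is bounded. The \emph{length} of~$v$ is the length $w(v)=|I_v|$ of its interval. Note that the intervals of the vertices of a connected subgraph have an interval as their union. Distances will always be measured on the real line: for $\tau\in\R$ and $Y\sub V$ we write $\dist(\tau,Y)$ for the distance of~$\tau$ from $\bigcup_{y\in Y}I_y$, and the distance between two vertices is that between their intervals.

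A set of vertices is \emph{serial} if any two of them can be named $u,v$ so that $\sup I_u\le\inf I_v$. It is \emph{thin} if it can be made serial by deleting at most~$k$ vertices. Subsets of thin sets are thin.

\begin{lem}\label{lem:thin}
Let $S$ be a thin set.
\begin{enumerate}[\rm(i)]
\item All but finitely many points of~$\R$ lie in at most $k+1$ of the intervals of~$S$.
\item If the intervals of~$S$ have length at most~$\lambda$ and all meet some interval~$J$, then their lengths sum to at most $|J|+(k+2)\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
The intervals of a serial set meet only in endpoints, which gives~(i). In~(ii), those of a serial subset of~$S$ lie in an interval of length $|J|+2\lambda$, and $k$ further intervals add at most~$k\lambda$.
\end{proof}

Thin separators arise from paths that fail to be removable:

\begin{lem}\label{lem:harm}
Let $G$ be connected, and let $P$ be a path whose vertex set is serial. If $G-V(P)$ has more than $k$ vertices but is not $k$-connected, then $G$ has a tight separation whose separator is non-empty and thin.
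\end{lem}

\begin{proof}
Some set $S_0$ of fewer than $k$ vertices separates two vertices $x,y$ in $G-V(P)$. Let $S\sub V(P)\cup S_0$ be a minimal set separating $x$ from~$y$ in~$G$. Then $S$ is non-empty and thin. By its minimality, each of its vertices has a neighbour in the component~$C$ of $G-S$ containing~$x$, and another in the component containing~$y$. So $(V(C)\cup S,\,V\sm V(C))$ is as desired.
\end{proof}

Call a vertex~$v$ \emph{critical} in a layout if $G$ has a tight separation whose separator is thin, contains~$v$, and contains no vertex shorter than~$v$. Our central result says that not all the vertices of positive length can be critical.

\begin{thm}\label{thm:layout}
There is an integer $f(k)\ge k+2$ for which the following holds. Consider a layout of an $f(k)$-connected graph in which at most $k$ vertices have infinite length and some vertex has positive finite length. Then some vertex of positive finite length is not critical.
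\end{thm}

\section{From layouts to paths}\label{sec:paths}

In this section we assume Theorem~\ref{thm:layout}, and derive the results stated in the Introduction with the same function~$f$. We use a standard consequence of Brouwer's theorem, a relative of the lemma of Knaster, Kuratowski and Mazurkiewicz~\cite{KKM}.

\begin{lem}\label{lem:brouwer}
Let $V_0\ne\emptyset$ be a finite set, and let $\Delta$ be the simplex of all functions $w\colon V_0\to[0,1]$ with sum~$1$. If $\Delta$ is covered by closed sets~$F_v$, one for each $v\in V_0$, then there is a $w\in\Delta$ such that $w\in F_v$ whenever $w(v)>0$.
\end{lem}

\begin{proof}
Given $\eta>0$, let $\lambda_v(w):=\max\{0,\eta-\dist(w,F_v)\}$, with $\lambda_v:=0$ if $F_v$ is empty. These functions are continuous, and their sum is positive. Dividing them by their sum we obtain a continuous map $\Delta\to\Delta$. It has a fixed point~$w_\eta$, and $w_\eta(v)>0$ implies $\dist(w_\eta,F_v)<\eta$. Any accumulation point of the~$w_\eta$ for $\eta\to0$ is as required.
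\end{proof}

\begin{proof}[Proof of Theorem~1]
Let $V_0:=V\sm X$, and note that $G[V_0]$ is connected. Every $w$ in the simplex~$\Delta$ on~$V_0$ defines a layout of~$G$, as follows. The \emph{weight} of a path in~$G[V_0]$ is the sum of $w(v)$ over its vertices. For $v\in V_0$, let $b(v)$ be the least weight of an $s$--$v$ path in~$G[V_0]$, and put
\[
I_v:=[\,b(v)-w(v),\,b(v)\,].
\]
For $x\in X$ put $I_x:=\R$. Every edge $uv$ of $G[V_0]$ satisfies $b(v)-w(v)\le b(u)$ as well as $b(u)-w(u)\le b(v)$, so $I_u$ meets~$I_v$. Thus we have a layout, in which each $v\in V_0$ has length~$w(v)$.

Let $F_v$ be the set of all $w\in\Delta$ in whose layout $v$ is critical. The endpoints of the bounded intervals depend continuously on~$w$. Hence $F_v$ is a finite union of sets defined by weak inequalities between continuous functions, and so it is closed.

Suppose that no path is as claimed in the theorem. We show that the sets~$F_v$ cover~$\Delta$. Given $w\in\Delta$, choose an $s$--$t$ path~$P$ in $G[V_0]$ of least weight, and subject to this with as few vertices as possible. Then $P$ is induced. So $s$ has at least $f(k)-1>k$ neighbours outside~$P$, and by assumption $G-V(P)$ is not $k$-connected. For every $v\in P$, the initial segment $sPv$ has weight~$b(v)$; hence $V(P)$ is serial. By Lemma~\ref{lem:harm}, $G$~has a tight separation with a non-empty thin separator~$S$. As $|S|\ge f(k)>|X|$, a shortest vertex $v$ of~$S$ lies in~$V_0$, and $w\in F_v$.

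Lemma~\ref{lem:brouwer} now provides a $w\in\Delta$ in whose layout all the vertices of positive finite length are critical. Since $w$ has sum~1, such vertices exist. This contradicts Theorem~\ref{thm:layout}.
\end{proof}

\begin{proof}[Proof of Theorem~2]
Let $H$ have $h$ vertices and $\ell$ edges. Put $g_0:=k+2\ell$ and $g_i:=f(g_{i-1})$ for $i=1,\dots,\ell$, and let $g:=g_\ell+h$. For each edge of~$H$ and each of its two ends, pick a neighbour in~$G$ of the corresponding branch vertex. As $g\ge 2\ell+h$, we can choose these $2\ell$ vertices distinct from each other and from the branch vertices. Deleting the branch vertices leaves a $g_\ell$-connected graph. We now link the $\ell$ pairs one after another, each time applying Theorem~1 with the vertices of the remaining pairs as~$X$ and deleting the path found. After $i$ steps the graph left is $g_{\ell-i}$-connected, and the $\ell$ paths extend to the desired subdivision.
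\end{proof}

\section{Regions and how to split them}\label{sec:regions}

This section and the next are devoted to the proof of Theorem~\ref{thm:layout}. We shall use the following constants, each large compared with those it is defined from, except that $\eps$ is small:
\begin{align*}
d&:=20(k+3)^2, & c&:=5(k+1)d, & \eps&:=1/(10c),\\
n&:=20(k+2)c, & M&:=1000\,n/\eps, & \Lambda&:=20(k+3)M/\eps,\\
m&:=4d(c+1), & f&=f(k):=\Lambda^{m+2}.
\end{align*}
Suppose that $G$ is $f$-connected and has a layout for which the theorem fails. For every vertex~$v$ of positive finite length we fix a tight separation $(A_v,B_v)$ witnessing that $v$ is critical, and denote its separator by~$S_v$.

Let $\rho_0>0$ be the greatest finite length of a vertex, attained by~$v_0$ say. Then $S_{v_0}$ consists of at least $f$ vertices of length at least~$\rho_0$. This implies:
\begin{txteq}\label{eq:nbrs}
Every non-empty set $C$ of vertices shorter than~$\rho_0$ has at least $f$ neighbours in $V\sm C$.
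\end{txteq}
For either these neighbours separate~$G$, or they are all the vertices outside~$C$ and so include~$S_{v_0}$.

Our plan is to find sets~$Y$ of shorter and shorter vertices such that, on average over the part of the line covered by~$Y$, not many more than $c$ neighbours of~$Y$ are present at a time. The average will be weighted towards some centre. The neighbours of~$Y$ may be very long, and it will be convenient to cut their intervals into pieces.

A \emph{port} of a vertex~$u$ is a pair $p=(u,J_p)$ such that $J_p\sub I_u$ is a bounded closed interval of positive length. We call $|J_p|$ the \emph{length} of~$p$. The port is \emph{attached} to a vertex~$y$ if $uy\in E$ and $J_p$ meets~$I_y$, and it is attached to a set if it is attached to one of its vertices. A~\emph{port system} for $Y\sub V$ is a finite set of ports of vertices outside~$Y$ such that
\begin{enumerate}[(P1)]
\item the intervals of distinct ports of the same vertex share at most one point;
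\item for every edge $uy$ with $y\in Y$ and $u\notin Y$, some port of~$u$ is attached to~$y$.
\end{enumerate}

Given a \emph{scale} $\rho>0$ and a \emph{centre} $z\in\R$, let $\mu$ be the measure on~$\R$ with density
\[
\varphi(\tau):=\exp\Big(-\frac{|\tau-z|}{M\rho}\Big).
\]
For non-empty $Y\sub V$ we define a smoothed version $o_Y$ of the indicator function of the set covered by~$Y$, and the \emph{extent} of~$Y$, by
\[
o_Y(\tau):=\exp\Big(-\frac{\dist(\tau,Y)}{10n\rho}\Big)
\quad\text{and}\quad
\ext(Y):=\int o_Y\,d\mu\ >0.
\]
A non-empty set $Y$ of vertices of length at most~$\rho$ is a \emph{region at scale}~$\rho$ if it has a port system~$\cP$, with ports of lengths between $\rho$ and~$n\rho$, such that for some centre
\begin{equation}\label{eq:region}
\sum_{p\in\cP}\Big(1+\frac{(k+2)\rho}{|J_p|}\Big)\,\mu(J_p)\ \le\ \big(c+\tfrac14\big)\ext(Y).
\end{equation}
The second term in the bracket anticipates Lemma~\ref{lem:thin}\,(ii): it will allow us to replace a port with a thin set of vertices to which it is attached.

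\begin{lem}\label{lem:start}
There is a region at scale~$\rho_0$.
\end{lem}

\begin{proof}
Let $Y$ be the set of all vertices of finite length. Cover their intervals by finitely many consecutive intervals of length~$n\rho_0$, and take these as ports of each of the at most $k$ vertices outside~$Y$. For any centre, the left-hand side of~\eqref{eq:region} is at most $2k\mu(\R)=4kM\rho_0$.

As $G[Y]$ is connected, $Y$ covers an interval. The set $S_{v_0}$ has a serial subset of at least $f-k\ge 2M$ vertices, which all have length~$\rho_0$. So the interval covered by~$Y$ has length at least~$2M\rho_0$. With its midpoint as the centre we have $\ext(Y)\ge 2(1-e^{-1})M\rho_0\ge M\rho_0$, and \eqref{eq:region} follows since $c\ge 4k$.
\end{proof}

Both sides of~\eqref{eq:region} change by the same factor when we translate or rescale the line. In studying a given region we may therefore assume that $\rho=1$ and $z=0$, and we shall do so from now on. Thus, $\varphi(\tau)=e^{-|\tau|/M}$.

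Suppose that every port~$p$ of a port system~$\cP$ for a non-empty set~$Y$ has length at most~$n$, and has been given a \emph{price} $a_p\in[1,d]$. Ports of price~$d$ are \emph{dear}, the others \emph{cheap}. We call $\cP$ \emph{affordable} if
\[
\cost(\cP):=\sum_{p\in\cP}a_p\,\mu(J_p)\ \le\ \big(c+\tfrac12\big)\ext(Y).
\]

When we split $Y$ along a thin separator we need new ports, but only in places where both halves of~$Y$ are present. Such places count towards the extent of both halves, and this pays for the new ports even if they are dear:

\begin{lem}\label{lem:split}
Let $Y$ be a set of vertices of length at most~$1$ with an affordable port system~$\cP$. Let $(A,B)$ be a separation whose separator~$S$ is thin and consists of vertices of positive length. If $Y$ meets both $A\sm B$ and $B\sm A$, then there is a non-empty set $Y'\sub Y$, contained in~$A$ or in~$B$, with an affordable port system~$\cP'$ such that
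\begin{enumerate}[\rm(i)]
\item $\cP'$ consists of the ports in~$\cP$ that are attached to~$Y'$, and some dear ports $(x,I_x)$ with $x\in Y\cap S$;
\item every cheap port in~$\cP'$ has the same price as in~$\cP$, and all the vertices of $Y\sm S$ to which it is attached lie in~$Y'$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider pairs of disjoint sets $Y_1,Y_2\sub Y$ with
\[
Y\sm B\sub Y_1\sub A\quad\text{and}\quad Y\sm A\sub Y_2\sub B
\]
such that, for $i=1,2$, every vertex in $Y_i\cap S$ has distance greater than~$n$ from every vertex in~$Y_{3-i}$. The sets $Y\sm B$ and $Y\sm A$ form such a pair. Choose one with $Y_1\cup Y_2$ maximal, and let $S':=Y\sm(Y_1\cup Y_2)\sub S$. There is no edge between $Y_1$ and~$Y_2$: its ends would have distance~0, so they would lie in $A\sm B$ and $B\sm A$. By maximality,
\begin{txteq}\label{eq:near}
every vertex in~$S'$ has distance at most~$n$ from some vertex in~$Y_1$, and from some vertex in~$Y_2$.
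\end{txteq}
Let $\cP_i$ consist of the ports in~$\cP$ attached to~$Y_i$ and the ports $(x,I_x)$ with $x\in S'$. This is a port system for~$Y_i$. Call the ports in $\cP_1\cap\cP_2$ \emph{shared}. We make the shared ports dear and leave all other prices as they are. Then (i) and~(ii) hold for either choice of $(Y',\cP')=(Y_i,\cP_i)$. It remains to show that one of these is affordable.

If a port $p=(u,J_p)\in\cP$ is attached to $y_1\in Y_1$ and to $y_2\in Y_2$, then $y_1,y_2$ have distance at most $|J_p|\le n$. So $y_1\in A\sm B$ and $y_2\in B\sm A$, giving $u\in S$. Thus all the shared ports are ports of vertices in~$S$. By (P1) and Lemma~\ref{lem:thin}\,(i), their intervals cover almost every point at most $k+1$ times. By~\eqref{eq:near} and the above, every point in one of these intervals has distance at most~$2n$ from both $Y_1$ and~$Y_2$. At such a point, $o:=\min\{o_{Y_1},o_{Y_2}\}$ is at least $e^{-1/5}>4/5$. Hence
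\[
\cost(\cP_1)+\cost(\cP_2)\ \le\ \cost(\cP)+2d\cdot\tfrac54(k+1)\int o\,d\mu\ =\ \cost(\cP)+\frac c2\int o\,d\mu.
\]

On the other hand, we have $o_{Y_1}+o_{Y_2}\ge o_Y+\frac12o$ at every point~$\tau$. This is clear if a vertex of~$Y$ closest to~$\tau$ lies in $Y_1\cup Y_2$. If it lies in~$S'$, then \eqref{eq:near} gives $o(\tau)\ge\frac45o_Y(\tau)$, so $2o(\tau)\ge o_Y(\tau)+\frac12o(\tau)$. Therefore
\[
\ext(Y_1)+\ext(Y_2)\ \ge\ \ext(Y)+\frac12\int o\,d\mu.
\]
The two values of $\cost(\cP_i)-(c+\frac12)\ext(Y_i)$ thus sum to at most~0, so one of them is at most~0.
\end{proof}

\section{From one scale to the next}\label{sec:scales}

We shall now prove that there is no smallest scale at which we can find a region.

\begin{prop}\label{prop:descent}
If there is a region at some scale $\rho\le\rho_0$, then there is a region at a scale of at most $\rho/\Lambda$ that contains a vertex of positive length.
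\end{prop}

\noindent
Starting from Lemma~\ref{lem:start} and applying this repeatedly, we obtain vertices of arbitrarily small positive length. As $G$ is finite, this contradiction will prove Theorem~\ref{thm:layout}.

Let $Y_0$ be the given region, normalized to have scale~1 and centre~0. Our first step is to choose the new scale~$\sigma$, and to split~$Y_0$ along the separations $(A_v,B_v)$ of its vertices longer than~$\sigma$. Any such vertex that survives will have a neighbour outside the remaining set, to which we can charge it.

\begin{lem}\label{lem:sweep}
There exist $\sigma\in\{\Lambda^{-1},\dots,\Lambda^{-m}\}$, a non-empty set $Y\sub Y_0$ with an affordable system~$\cP$ of ports of length at least~$\sigma$, and a partition of
\[
T:=\{\,v\in Y\mid w(v)>\sigma\,\}
\]
into possibly empty sets~$T_p$, one for each $p\in\cP$, such that the following statements hold for all~$p$.
\begin{enumerate}[\rm(i)]
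\item The set $T_p$ is thin. For every $v\in T_p$, the port~$p$ is attached to~$v$ and $w(v)\le|J_p|$.
\item If $T_p\ne\emptyset$, then $p$ is not attached to $Y\sm T$.
\item If $p$ is cheap, then $|J_p|\ge1$ and $a_p=1+(k+2)/|J_p|$, and every vertex in~$T_p$ is longer than~$\Lambda\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a port system witnessing that $Y_0$ is a region, and discard the ports not attached to~$Y_0$. Give every port~$p$ the price $1+(k+2)/|J_p|\le k+3<d$, and let $\ell_p$ be the least length of a vertex in~$Y_0$ to which it is attached. The intervals $(\sigma,\Lambda\sigma]$ are disjoint for the $m$ possible values of~$\sigma$. By~\eqref{eq:region}, we can thus choose~$\sigma$ so that the values $\mu(J_p)$ of the ports with $\ell_p\in(\sigma,\Lambda\sigma]$ sum to at most $(c+1)\ext(Y_0)/m$. Make these ports dear. This increases the cost by at most $\frac14\ext(Y_0)$, so we have an affordable port system for~$Y_0$.

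Starting with $Y=Y_0$, we now go through the vertices $v\in Y_0$ with $w(v)>\sigma$ in order of non-increasing length. If $v$ still lies in~$Y$ when its turn comes, and $Y$ meets both $A_v\sm B_v$ and $B_v\sm A_v$, we replace $Y$ and its port system with those provided by Lemma~\ref{lem:split} for $(A_v,B_v)$. Whether or not we have done so, suppose that $v$ now lies in~$Y$. Then one of the sets $A_v\sm B_v$ and $B_v\sm A_v$ misses~$Y$. Since $(A_v,B_v)$ is tight, $v$~has a neighbour~$u$ in this set. By~(P2), some port of~$u$ is attached to~$v$; choose one as the \emph{owner} of~$v$. Note that, by the choice of~$u$,
\begin{txteq}\label{eq:owner}
at this time all the neighbours of $u$ in~$Y$ lie in~$S_v$, and hence are at least as long as~$v$.
\end{txteq}

Let $Y$ and $\cP$ be the set and the port system with which this process ends. The owner of any $v\in T$ lies in~$\cP$, by Lemma~\ref{lem:split}\,(i). Let $T_p$ be the set of vertices in~$T$ owned by~$p$.

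The original ports have length at least~1. A~port created when we consider~$v$ has the form $(x,I_x)$ with $x\in S_v$, so it is at least as long as~$v$ and as all the vertices considered later. Hence all ports have length at least~$\sigma$, and every vertex in~$T$ is at most as long as its owner. The rest of~(i), as well as~(ii), follows by applying \eqref{eq:owner} to the first vertex of~$T_p$ that we considered.

For~(iii), let $p\in\cP$ be cheap. By Lemma~\ref{lem:split} it is an original port and has kept its original price. Given $v\in T_p$, let $y\in Y_0$ be a vertex of length~$\ell_p$ to which $p$ is attached. Then $w(y)\le w(v)$. If $w(y)<w(v)$, then $y$ lies in none of the separators used before $v$ received its owner. By Lemma~\ref{lem:split}\,(ii), $y$~was then still in~$Y$, contradicting~\eqref{eq:owner}. So $\ell_p=w(v)>\sigma$. Since $p$ was not made dear at the start, this implies $w(v)>\Lambda\sigma$.
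\end{proof}

Let us fix the objects provided by Lemma~\ref{lem:sweep}. Our new region will be
\[
Y^*:=Y\sm T.
\]
To obtain a port system for it, we replace every $p\in\cP$ for which $T_p\ne\emptyset$ with the ports $(v,I_v)$ for $v\in T_p$, and keep the other ports in~$\cP$. By Lemma~\ref{lem:sweep}\,(ii), the resulting set~$\cQ$ is a port system for~$Y^*$. Let $\cQ_1$ be the set of its ports that are, or replace, cheap ports of~$\cP$, and let $\cQ_2:=\cQ\sm\cQ_1$. All the ports in~$\cQ$ have lengths between $\sigma$ and~$n$. By Lemma~\ref{lem:sweep}\,(iii), those in~$\cQ_1$ have length at least~$\Lambda\sigma$. Write $\mu(\cQ_i)$ for the sum of $\mu(J_p)$ over all $p\in\cQ_i$.

\begin{lem}\label{lem:push}
$\mu(\cQ_1)+20(k+3)\,\mu(\cQ_2)\le(1+\eps)\cost(\cP)$.
\end{lem}

\begin{proof}
Let $p\in\cP$ and $\lambda:=\min\{1,|J_p|\}$. By Lemmas \ref{lem:sweep}\,(i) and~\ref{lem:thin}\,(ii), the lengths of the vertices in~$T_p$ sum to at most $|J_p|+(k+2)\lambda$. Every point of their intervals has distance at most~$2n$ from every point of~$J_p$, and over this distance $\varphi$ changes by a factor of at most $e^{2n/M}\le1+\eps$. So whether it is kept or replaced, $p$~contributes at most
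\[
(1+\eps)\big(1+(k+2)\lambda/|J_p|\big)\,\mu(J_p)
\]
to $\mu(\cQ_1)+\mu(\cQ_2)$. If $p$ is cheap, this is $(1+\eps)a_p\mu(J_p)$. If $p$ is dear it is at most $(1+\eps)(k+3)\mu(J_p)$, and $a_p=20(k+3)^2$.
\end{proof}

We do not know yet that $Y^*$ is non-empty. It is here that we use the connectivity of~$G$: it ensures that $Y^*$ covers nearly as much of the line as $Y$ does. Let $U$ be the union of the intervals of~$Y^*$, put $\theta:=\ln(100/\eps)$, and let
\[
Z:=\{\,z\in\R\mid [\,z-\theta M\sigma,\ z+\theta M\sigma\,]\sub U\,\}.
\]
Note that $\theta M\sigma\le\theta M/\Lambda\le1$.

\begin{lem}\label{lem:cover}
$\mu(Z)\ge(1-\eps)\ext(Y)$. In particular, $Y^*$ contains a vertex of positive length.
\end{lem}

\begin{proof}
Let $a:=\dist(0,Y)$, and put $\gamma:=e^{-a/M}$ and $b:=a+\theta M$. The points~$\tau$ with $|\tau|\ge a$ have measure $2M\gamma$. For $|\tau|<a$ we have $\dist(\tau,Y)\ge a-|\tau|$, and hence $o_Y(\tau)\varphi(\tau)\le\gamma e^{-(a-|\tau|)/(20n)}$. Therefore
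\[
\ext(Y)\le 2M\gamma+40n\gamma\le 3M\gamma.
\]
By Lemma~\ref{lem:push}, the measures of the intervals of all the ports in $\cP\cup\cQ$ sum to at most $3\cost(\cP)\le 10cM\gamma$. Each such interval that meets $[-b,b]$ has measure at least $\sigma e^{-(b+n)/M}\ge\frac12\sigma\gamma e^{-\theta}$. So the number of ports in $\cP\cup\cQ$ whose intervals meet $[-b,b]$ is at most
\[
20cMe^{\theta}/\sigma\ \le\ 2\cdot10^4c^2M\Lambda^m\ <\ f.
\]
Every vertex in~$T$ has its whole interval as a port in~$\cQ$, and $\cP$ is a port system for~$Y$. Hence:
\begin{txteq}\label{eq:few}
The vertices of~$Y$ whose intervals lie in $[-b,b]$ have, between them, fewer than $f$ neighbours outside~$Y^*$.
\end{txteq}

As $G$ has minimum degree at least~$f$, each of these vertices has a neighbour in~$Y^*$. So the interval of every vertex of~$Y$ meets the set
\[
U^+:=U\cup(-\infty,-b]\cup[b,\infty).
\]
The vertices in~$Y^*$ are shorter than~$\rho_0$. By \eqref{eq:nbrs} and~\eqref{eq:few}, the interval covered by a component of $G[Y^*]$ is therefore never contained in~$[-b,b]$. Hence $U^+=(-\infty,g_1]\cup[g_2,\infty)$ for some $g_1\le g_2$; if $U^+=\R$ we take $g_1=g_2=b$. Since $g_1,g_2\in U^+$, we have $|g_1|,|g_2|\ge a$.

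A vertex of~$Y$ at distance~$a$ from~0 has its interval in $[-a-1,a+1]$, and this interval meets~$U$. Considering the component of $G[Y^*]$ that it meets, we see that $U$ contains $[a+1,b]$ or $[-b,-a-1]$. Thus,
\[
\ext(Y)\ \ge\ M\gamma\,(e^{-1/M}-e^{-\theta})\ \ge\ M\gamma/2.
\]

It remains to estimate what the points outside~$Z$ contribute to $\ext(Y)$. Every such point~$\tau$ satisfies $|\tau|\ge b-1$ or $g_1-1<\tau<g_2+1$. The points of the first kind have measure
\[
2M\gamma e^{-\theta}e^{1/M}\le 4\eps M\gamma/100.
\]
Let $\tau$ be a point of the second kind, at distance~$x$ from $\{g_1,g_2\}$ say. The intervals of~$Y$ meet~$U^+$ and have length at most~1, so $\dist(\tau,Y)\ge x-1$. As also $\varphi(\tau)\le\gamma e^{x/M}$, we have $o_Y(\tau)\varphi(\tau)\le2\gamma e^{-x/(20n)}$. So these points contribute at most $160n\gamma=16\eps M\gamma/100$. Altogether,
\[
\ext(Y)-\mu(Z)\ \le\ \eps M\gamma/5\ \le\ \eps\ext(Y).\qedhere
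\]
\end{proof}

So far, our bound of $c+\frac14$ from~\eqref{eq:region} has deteriorated to a little more than $c+\frac12$. We recover this loss by choosing the new centre well. At the new scale the ports in~$\cQ_1$ are very long, so their contribution is essentially the number of their intervals that contain the centre. Being an integer, this number can be rounded down.

\begin{proof}[Proof of Proposition~\ref{prop:descent}]
For $z\in\R$ and $p\in\cQ$ let
\[
\pi_p(z):=\frac1{2M\sigma}\int_{J_p}\exp\Big(-\frac{|\tau-z|}{M\sigma}\Big)\,d\tau\ \le\ 1.
\]
This is the measure of~$J_p$ for the scale~$\sigma$ and the centre~$z$, divided by that of the whole line. Let $q(z)$ be the number of ports $p\in\cQ_1$ with $z\in J_p$, and let $r(z)$ be the sum of $\pi_p(z)$ over all the other ports in~$\cQ$. We average these functions with respect to the old measure~$\mu$. Clearly, $\int q\,d\mu=\mu(\cQ_1)$.

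Since $\varphi(z)\le\varphi(\tau)e^{|\tau-z|/M}$, changing the order of integration gives
\[
\int\pi_p\,d\mu\ \le\ \frac{\mu(J_p)}{1-\sigma}\ \le\ 2\mu(J_p)
\]
for every $p\in\cQ$. Now let $p\in\cQ_1$. At any point~$z$ at distance $x>0$ from~$J_p$ we have $\pi_p(z)\le\frac12e^{-x/(M\sigma)}$ and $\varphi(z)\le e^{(x+n)/M}\mu(J_p)/|J_p|$. As $|J_p|\ge\Lambda\sigma$, this yields
\[
\int_{\R\sm J_p}\pi_p\,d\mu\ \le\ \frac{M\sigma\, e^{n/M}}{1-\sigma}\cdot\frac{\mu(J_p)}{|J_p|}\ \le\ \frac{2M}{\Lambda}\,\mu(J_p)\ =\ \frac{\eps\,\mu(J_p)}{10(k+3)}.
\]
Using Lemmas \ref{lem:push} and~\ref{lem:cover}, and that $(1+\eps)^2/(1-\eps)\le1+4\eps$, we obtain
\begin{align*}
\int\big(q+10(k+3)\,r\big)\,d\mu\ &\le\ (1+\eps)\,\mu(\cQ_1)+20(k+3)\,\mu(\cQ_2)\\
&\le\ (1+\eps)^2\big(c+\tfrac12\big)\ext(Y)\\
&\le\ (1+4\eps)\big(c+\tfrac12\big)\,\mu(Z)\ <\ (c+1)\,\mu(Z).
\end{align*}
So there is a point $z\in Z$ with $q(z)+10(k+3)\,r(z)<c+1$. As $q(z)$ and~$c$ are integers, we have $q(z)\le c$, and hence
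\begin{equation}\label{eq:round}
q(z)+(k+3)\,r(z)\ \le\ q(z)+\frac{c+1-q(z)}{10}\ \le\ c+\frac1{10}.
\end{equation}

We claim that $Y^*$ is a region at scale~$\sigma$, with centre~$z$. Cut every port $p\in\cQ$ into $\lceil|J_p|/(n\sigma)\rceil$ ports of equal length. This gives a port system for~$Y^*$ whose ports have lengths between $\sigma$ and~$n\sigma$. Those cut from~$\cQ_1$ have length at least~$n\sigma/2$, since $\Lambda\ge n$. The bracket in~\eqref{eq:region}, taken at scale~$\sigma$, is thus at most $1+2(k+2)/n=1+\eps$ for these ports, and at most $k+3$ for all ports. By~\eqref{eq:round}, the left-hand side of~\eqref{eq:region} divided by $2M\sigma$ is at most
\[
(1+\eps)\,q(z)+(k+3)\,r(z)\ \le\ c+\tfrac1{10}+\eps c\ =\ c+\tfrac15.
\]
Since $z\in Z$, the right-hand side of~\eqref{eq:region} divided by $2M\sigma$ is at least
\[
\big(c+\tfrac14\big)(1-e^{-\theta})\ =\ \big(c+\tfrac14\big)\Big(1-\frac1{1000c}\Big)\ \ge\ c+\tfrac15.
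\]
So $Y^*$ is a region at scale $\sigma\le1/\Lambda$. By Lemma~\ref{lem:cover}, it contains a vertex of positive length.
\end{proof}

This completes the proof of Theorem~\ref{thm:layout}, and with it the proofs of Theorems 1 and~2. As $\Lambda$ is polynomial in~$k$ and $m=O(k^5)$, our function~$f$ satisfies the bound stated in the Introduction.

\section{Outlook}\label{sec:outlook}

As a route to the path removal conjecture, Thomassen proposed a stronger statement (see~\cite{KO}): that for any $\ell$ vertices in a graph of large enough connectivity, the vertex set has a partition $(S,T)$, with the given vertices in~$S$, such that both classes induce $\ell$-connected subgraphs and every vertex in~$S$ has at least $\ell$ neighbours in~$T$. K\"uhn and Osthus~\cite{KO} proved that such a partition exists if no vertices are prescribed. We could not have taken this route, because the statement fails for every $\ell\ge3$, even if only one vertex is prescribed:

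\begin{prop}
For every $h\ge3$ there is an $h$-connected graph with a vertex~$x$ that lies in no vertex set~$S$ each of whose vertices has at least three neighbours in~$S$ and at least one neighbour outside~$S$.
\end{prop}

\begin{proof}
Let $K$ be a complete graph on $h2^h$ vertices. For every set~$\cC$ of subsets of~$V(K)$ we define a rooted tree $T(\cC)$ whose leaves send edges to~$K$. If $|\cC|\le h$, there are $h$ vertices in~$K$ such that every set in~$\cC$ contains all or none of them; let $T(\cC)$ be a single vertex joined to these. If $|\cC|>h$, pick distinct sets $C_1,\dots,C_h\in\cC$, and join a new root to the roots of disjoint copies of the trees $T(\cC\sm\{C_i\})$.

Let $G$ consist of~$K$ and the tree for the set of all subsets of~$V(K)$, and let $x$ be the root of this tree. Then $G$ is $h$-connected, since it arises from~$K$ by repeatedly adding a vertex with $h$ neighbours among the earlier ones.

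Suppose $x$ lies in a set~$S$ as stated, and let $C:=S\cap V(K)$. Every vertex of the tree that lies in~$S$ and is not a leaf has at least two children in~$S$. If it is the root of a copy of $T(\cC)$ with $C\in\cC$, then $C$ is omitted from~$\cC$ for at most one of these children. We can therefore descend from~$x$, within~$S$, to a leaf~$y$ whose neighbours in~$K$ lie all in~$C$ or all outside~$C$. Its only other neighbour is its parent, which lies in~$S$. So $y$ has either no neighbour outside~$S$ or only one neighbour in~$S$, a contradiction.
\end{proof}

Our proof of Theorem~1 leaves two questions unanswered. The first concerns the growth of~$f$. We have made no attempt to optimize our constants, but the choice of the new scale in Lemma~\ref{lem:sweep} makes our bound exponential. Can $f$ be chosen polynomial, or even linear?

The second question is algorithmic. Given suitable weights, our path is found by a shortest path computation, but the existence of these weights rests on a fixed point theorem. Can the path in Theorem~1 be found in polynomial time?

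\end{document}
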